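\documentclass[reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\push}{\mathrm{push}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bR}{\mathbb{R}}

\begin{document}
\title{\Large\bfseries Point-pushing actions by homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pushing a marked point around loops in a closed oriented surface $S$ of genus $g\geq 2$ embeds $\pi_1(S)$ in the mapping class group of the marked surface. Bestvina, Church and Souto proved that no finite-index subgroup of this group is realised by diffeomorphisms. We prove that, for every $g\geq 2$, the whole group is realised by homeomorphisms. The action extends to the blow-up of the marked point and is Fuchsian on the boundary circle. This answers a question of Mann and Tshishiku. We deduce that the disc-pushing and handle-pushing subgroups, which are fundamental groups of closed $3$-manifolds, are realised by homeomorphisms as well.
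\end{abstract}

\section{Introduction}

Let $M$ be a connected manifold and $p$ a point in its interior. Dragging $p$ around loops defines the \emph{point-pushing homomorphism}. The \emph{Nielsen realisation problem} for it asks for a homomorphism completing the diagram
\[\begin{tikzcd}
& \Homeo(M,p) \ar[d] \\
\pi_1(M,p) \ar[r,"\push"'] \ar[ur,dashed] & \pi_0(\Homeo(M,p)),
\end{tikzcd}\]
or its analogue for diffeomorphisms. Palmer and Tillmann \cite{PT} determine the point-pushing maps up to homotopy when $M$ has boundary and dimension at least $3$. They observe that lifts exist in their examples, where $\pi_1(M)$ is free. Our main goal is to solve the problem in the most classical case in which there is a relation to satisfy, that of a closed oriented surface $S$ of genus $g\geq 2$. Here a lift amounts to a flat structure on the product bundle $S\times S\to S$ having the diagonal as a leaf.

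For such a surface, $\push$ is the first map in the Birman exact sequence \cite{Bir}
\[
1\longrightarrow \pi_1(S,p)\longrightarrow \Mod(S,p)\longrightarrow \Mod(S)\longrightarrow 1 .
\]
Bestvina, Church and Souto \cite{BCS} proved that no finite-index subgroup of $\pi_1(S,p)$ lifts to diffeomorphisms, or even to homeomorphisms that are differentiable at $p$ together with their inverses: the derivative at $p$ would violate Milnor's inequality. Tshishiku \cite{Tsh} extended this to many locally symmetric manifolds. For homeomorphisms this obstruction disappears, and Mann and Tshishiku \cite[\S 2.1]{MT} ask whether $\push$ lifts to homeomorphisms of $(S,p)$, or of the blow-up $\hat S$ obtained by replacing $p$ with a boundary circle.

The results on homeomorphisms for related groups are negative. Mapping class groups \cite{Mar,MS} and braid groups on sufficiently many strands \cite{Che} are not realised, and the Torelli group is not realised by area-preserving homeomorphisms \cite{CM}. On the positive side, Kotschick and Morita \cite{KM} and Bowden \cite{Bow} construct flat surface bundles after adding handles with trivial monodromy to the base, which changes the group. We show that for point-pushing no handles need to be added.

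Our second goal concerns two relatives of the point-pushing subgroup, whose smooth realisation is also raised in \cite[\S 2.1]{MT}. The \emph{disc-pushing subgroup} is its preimage in the mapping class group of $\hat S$ relative to the boundary. It is isomorphic to the fundamental group of the unit tangent bundle of $S$ \cite[\S 4.2]{FM}. Gluing a one-holed torus to $\hat S$ turns it into the \emph{handle-pushing subgroup} of the mapping class group in genus $g+1$.

\paragraph{Outline and results.}
We prove the following for every $g\geq 2$.

\begin{thm}\label{t:point}
The point-pushing homomorphism lifts to a homomorphism $\pi_1(S,p)\to\Homeo(S,p)$. The lift can be chosen to extend to the blow-up $\hat S$, with boundary action conjugate to any given Fuchsian action of $\pi_1(S,p)$ on the circle.
\end{thm}

The second statement also answers the question in \cite[\S 2.1]{MT} of whether a circle action with maximal Euler class can extend to a one-holed surface of positive genus.

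\begin{thm}\label{t:disc}
The disc-pushing subgroup lifts to the group of homeomorphisms of $\hat S$ fixing the boundary pointwise. Consequently the handle-pushing subgroup is realised by homeomorphisms of the closed surface of genus $g+1$.
\end{thm}

In Section \ref{s:orbit} we add marked points so that one generator $a$ of $\pi_1(S)$ becomes pseudo-Anosov, and write the surface relation as $bab^{-1}=ca$. The letters of $c$ each occur twice, and a pair of curves in minimal position is unique up to homeomorphism. This lets us choose lifts for which the error in the relation preserves a very long curve and moves points a bounded distance (Section \ref{s:matching}). Conjugation by a high power of $a$ makes such an error uniformly small (Section \ref{s:leafwise}), and a single handle can absorb a small error (Section \ref{s:absorb}). These steps are combined in Section \ref{s:relation}, which solves the relation away from the marked points. Section \ref{s:punctures} treats the marked points and proves Theorem \ref{t:point}. Section \ref{s:disc} contains the proof of Theorem \ref{t:disc} and applications to Atiyah--Kodaira bundles and to manifolds of higher dimension.

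Several ingredients are borrowed. The infinite product in Lemma \ref{l:absorb} is the trick of Anderson and Mather \cite{And,Mat}, and the rearrangement of commutators in Section \ref{s:punctures} is from Burago, Ivanov and Polterovich \cite{BIP}. The map $F$ of Section \ref{s:leafwise} is a version of Smale's DA construction \cite{Sma}, and the contraction of bounded errors is in the spirit of Handel's global shadowing \cite{Han}. Our actions are only continuous. We do not decide whether disc-pushing or handle-pushing is realised by diffeomorphisms.

\tableofcontents

\section{Pushing an orbit}\label{s:orbit}

Write $\pi=\pi_1(S,p)$ and $[x,y]=xyx^{-1}y^{-1}$. We compose loops in the order that makes $\push$ a homomorphism.

Pushing one point along a simple closed curve gives a multitwist, so we push several points at once. Fix a non-trivial finite group $\Delta$ acting smoothly and freely on $S$, not necessarily preserving the orientation. In every genus one may take $\Delta$ to be generated by a free orientation-reversing involution. Put $P=\Delta p$, give $S^\circ=S\smallsetminus P$ a complete hyperbolic metric of finite area, and let $\Mod$ be its pure mapping class group. Unless stated otherwise, homeomorphisms of $S$ preserve the orientation, and homeomorphisms and isotopies fix $P$ pointwise.

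\begin{defn}
The \emph{orbit-pushing homomorphism} $\rho\colon\pi\to\Mod$ sends $\gamma$ to the mapping class that pushes $\delta p$ along $\delta\gamma$ for all $\delta\in\Delta$ simultaneously.
\end{defn}

Forgetting all marked points except $p$ recovers $\push$. Hence $\rho$ is injective, and we identify $\pi$ with its image.

\begin{lem}\label{l:pA}
Some non-separating simple closed curve $\gamma$ in $S$ has $\rho(\gamma)$ pseudo-Anosov.
\end{lem}
\begin{proof}
A free action does not contain the hyperelliptic involution, so each non-trivial element of $\Delta$ has nowhere dense fixed set in $\mathcal{PML}(S)$. Choose a pseudo-Anosov class of $S$ whose attracting point avoids these sets, and let $\gamma$ be the image of a non-separating curve under a high power of it. Then the curves $\delta\gamma$ are pairwise non-homotopic and together fill $S$.

Suppose that $\rho(\gamma^k)$, $k\geq 1$, preserves an essential non-peripheral curve in $S^\circ$. If that curve bounds a disc in $S$, the disc contains two points of $P$, and two of the loops $\delta\gamma^k$ are freely homotopic. This is excluded. Otherwise, forgetting all marked points but $\delta p$ shows that pushing along $\delta\gamma^k$ preserves the curve, so $\delta\gamma$ can be homotoped off it \cite{Kra}. This holds for every $\delta$, contradicting filling.
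\end{proof}

\begin{notation}
The \emph{singular points} of a pseudo-Anosov class are the zeros of its quadratic differential together with $P$. Among the elements of $\pi$ that are pseudo-Anosov and represented by non-separating simple closed curves, fix one, $a$, with the largest number of singular points.

Let $Z\supseteq P$ be its singular set and $f$ its affine representative. In flat coordinates $f(x,y)=(x/\kappa,\kappa y)$ with $\kappa>1$. Let $\cV$ be the vertical foliation, and let $\Lambda$ and $\Lambda^+$ be the geodesic laminations of the horizontal and vertical foliations.

A curve or lamination is \emph{$\cV$-transverse} if it misses $Z$ and is transverse to $\cV$. Slitting the horizontal foliation along its singular leaves gives a $\cV$-transverse lamination isotopic to $\Lambda$ (see \cite{CB,Lev}). We isotope the flat structure so that $\Lambda$ itself is $\cV$-transverse.

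Complete $a$ to a standard generating set $a,b,t_2,s_2,\dots,t_g,s_g$, with relation
\begin{equation}\label{eq:relation}
bab^{-1}=ca,\qquad c=[t_g,s_g]\cdots[t_2,s_2].
\end{equation}
Abbreviate $t=t_2$ and $s=s_2$. Spell out $c=y_m\cdots y_1$ as a word of length $m=4g-4$, so that $y_4y_3y_2y_1=tst^{-1}s^{-1}$. Define geodesic laminations
\[
\lambda_i=y_i\cdots y_1\,ab\,\Lambda\qquad(0\leq i\leq m).
\]
Thus $\lambda_m=b\Lambda$ and $\lambda_0=a\lambda_m$.
\end{notation}

Distinct translates of $\Lambda$ are minimal, filling and transverse to each other. Convergence of laminations is meant in the Hausdorff topology.

Call a geodesic in $\mathbb H^2$ \emph{admissible} if it does not cross two non-adjacent sides of any complementary polygon of the lift of $\Lambda^+$. This condition is closed and invariant under $a$. It holds for the geodesic representative of a $\cV$-transverse curve, since such a curve meets a lifted singular leaf in at most one prong.

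\begin{lem}\label{l:converge}
Let $\mu$ be a simple closed geodesic, or a translate of $\Lambda$ other than $\Lambda^+$, with admissible leaves. Then $a^{-k}\mu$ converges to $\Lambda$ as $k\to\infty$.
\end{lem}
\begin{proof}
Every limit is the union of $\Lambda$ and some diagonals of its complementary polygons \cite[\S 5]{CB}. A diagonal is not admissible, because the vertices of a polygon of $\Lambda$ lie beyond the successive sides of the corresponding polygon of $\Lambda^+$.
\end{proof}

\begin{lem}\label{l:generators}
The laminations $\lambda_0,\dots,\lambda_m$ are distinct. The generators can be chosen so that $\lambda_0$ and $\lambda_m$ are $\cV$-transverse.
\end{lem}
\begin{proof}
The stabiliser of $\Lambda$ in $\Mod$ is virtually cyclic \cite{Iva}, so it meets $\pi$ in $\langle a\rangle$. If $\lambda_i=\lambda_j$ with $i\neq j$, a non-empty subword of $c$ is conjugate to a power of $a$. This is impossible, since the subword is non-trivial in $\pi$ and has exponent sum zero in $a$. Similarly $b\Lambda$ is neither $\Lambda$ nor $\Lambda^+$, because $b^{-1}ab\notin\langle a\rangle$.

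We claim that the leaves of $b\Lambda$ are admissible. The element $a^kb^{-1}$ is represented by a non-separating simple closed curve. By north--south dynamics \cite{Iva,MM}, it is pseudo-Anosov for large $k$, and its invariant foliations converge projectively to $\Lambda^+$ and $b\Lambda$. A quadratic differential depends continuously on its pair of foliations \cite{GM}. So the differential $q$ with vertical foliation $\Lambda^+$ and horizontal foliation $b\Lambda$ is a limit of differentials of the classes $a^kb^{-1}$. Each of these has at most $|Z|$ singular points, by the choice of $a$, and hence so does $q$.

On the other hand, $\Lambda^+$ has $|Z|$ complementary regions. They correspond to the components of the graph formed by the singular points and vertical saddle connections of $q$. Thus $q$ has no vertical saddle connection, and its vertical foliation is isotopic to $\cV$. Its non-singular horizontal leaves are transverse to this foliation, which proves the claim.

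By Lemma \ref{l:converge}, $a^{-k}b\Lambda$ and $a^{1-k}b\Lambda$ are $\cV$-transverse for large $k$. Replace $b$ by $a^{-k}b$ and conjugate the $t_i$ and $s_i$ by $a^{-k}$. This preserves \eqref{eq:relation}.
\end{proof}

From now on the generators are chosen as in Lemma \ref{l:generators}.

\section{Matching pairs of curves}\label{s:matching}

In this section curves and maps depend on a parameter $n$, which we suppress, and \emph{bounded} means bounded independently of $n$. Let $d$ be the flat metric, lifted to the universal cover of $S^\circ$. Every homeomorphism lifts to a quasi-isometry of $d$, and a bound on hyperbolic distance gives a bound on $d$-distance.

\begin{defn}
A sequence of homeomorphisms in a single mapping class is \emph{bounded} if they have lifts at bounded $d$-distance from a lift of one fixed representative. Composites and inverses of bounded sequences are bounded.

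A sequence of simple closed curves is \emph{tame} if their geodesic representatives converge to a translate of $\Lambda$, called the \emph{limit}, and their lifts lie within bounded hyperbolic distance of geodesics.
\end{defn}

The \emph{pieces} of a pair of curves in minimal position are the components of the complement of their union. A lifted piece is determined by the side of each lifted curve on which it lies. So a mapping class taking one pair to another, up to isotopy, induces a bijection between their pieces. The same is true for pairs of transverse laminations. When the curves converge to the laminations, the two bijections agree on any given finite set of pieces for large $n$.

\begin{lem}\label{l:match}
Let $(A,A')$ and $(B,B')$ be pairs of non-isotopic simple closed curves in minimal position, and let $y\in\Mod$ take the isotopy classes of $A,A'$ to those of $B,B'$.
\begin{enumerate}
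\item[(i)] Some representative of $y$ carries $(A,A')$ to $(B,B')$. It can be taken to be the identity on any given union of disjoint discs about the points of $P$ that misses the four curves.
\item[(ii)] Suppose that $y$ is fixed, that the four curves are tame, and that $A$ and $A'$ have distinct limits. Then any such representatives form a bounded sequence.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is the uniqueness of minimal position for two curves \cite[\S\S 1.2, 2.3]{FM}.

For (ii), consider first the lifted pieces of the geodesic pair isotopic to $(B,B')$. They are convex polygons. Since the limits are transverse and filling, compactness shows that their angles are bounded below and that their $d$-diameters are bounded. (A piece containing a puncture lifts to a bounded neighbourhood of a horoball, and a horoball has finite $d$-diameter.)

Now take any tame pair in minimal position in the same isotopy classes. Each of its lifted pieces lies within bounded distance of every half-plane defining the corresponding convex polygon. By the bound on the angles, it lies within bounded distance of the polygon itself.

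Apply this to $(B,B')$ and to the image of $(A,A')$ under a fixed diffeomorphism $u$ in the class $y$ that is the identity near $P$. A representative as in (i) and the map $u$ send each lifted piece close to the same polygon. So their lifts are at bounded distance.
\end{proof}

In particular, we may alter such a representative by any isotopy compactly supported in the pieces, without losing boundedness.

\begin{lem}\label{l:close}
Let $\lambda$ and $\mu$ be distinct translates of $\Lambda$. If the tangent lines of two smooth simple closed curves are sufficiently close to those of $\lambda$ and of $\mu$ respectively, then the curves are in minimal position, and their lifts lie within a uniform distance of geodesics.
\end{lem}
\begin{proof}
By compactness, long segments of the curves are $C^1$-close to segments of leaves. So the lifts are quasi-geodesics with constants as good as we like. They cross at angles bounded below, so two lifts cannot meet twice.
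\end{proof}

\section{Leafwise maps}\label{s:leafwise}

Let $T$ be the leaf space of the lift of $\cV$ to the universal cover of $S^\circ$. It is an $\bR$-tree with metric $|dx|$. The projection to $T$ is $1$-Lipschitz for $d$, and a lift of $f$ acts on $T$ by a homothety of ratio $1/\kappa$.

\begin{defn}
A diffeomorphism is \emph{leafwise} if it is isotopic to the identity along the leaves of $\cV$, by an isotopy supported away from $Z$.

We fix a representative $F$ of $a$, smooth away from $Z$, that sends each vertical leaf to the same leaf as $f$ does. We require that near $Z$ it is $f$ followed by $(x,y)\mapsto(x,y/\kappa^2)$. Thus $F$ is a similarity of ratio $1/\kappa$ near $Z$.
\end{defn}

\begin{lem}\label{l:squeeze}
Let $D'$ be a neighbourhood of $Z$ and let $\varepsilon>0$. The following holds for all large $n$. For any two $\cV$-transverse curves $G,G'$ missing $D'$, there is a leafwise map $\omega$ such that the tangent lines of $\omega F^{-n}(G)$ and of $\omega F^{-n}(G')$ are $\varepsilon$-close to those of $\Lambda$.
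\end{lem}
\begin{proof}
Choose a smooth train track that is $\varepsilon/2$-close to $\Lambda$ in this sense, with a neighbourhood $N$ whose ties are vertical. The complement of $N$ is a thickening, along vertical leaves, of a neighbourhood of $Z$ together with finitely many arcs running from $Z$ into the cusps of the complement of $\Lambda$. These arcs cross the same leaves as initial segments of the horizontal prongs.

The set $F^{-n}(D')$ contains disjoint arcs transverse to $\cV$ that cross the same leaves as initial segments of the prongs, of length proportional to $\kappa^n$. For large $n$ we can therefore move it along the leaves until it covers the complement of $N$. The two curves then lie in $N$, transverse to the ties. Compressing $N$ along its ties makes them $C^1$-close to the track.
\end{proof}

\begin{lem}\label{l:small}
For every $\varepsilon>0$ there are a $\cV$-transverse simple closed curve $G$ and a number $\eta>0$ with the following property. Let $e$ be a homeomorphism isotopic to the identity with $e(G)=G$. If the lift of $e$ commuting with deck transformations changes the projection of every point to $T$ by less than $\eta$, then $e$ is $\varepsilon$-close to the identity.
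\end{lem}
\begin{proof}
Let $\gamma$ be a simple closed geodesic close to $\Lambda$. Since $\cV$ is minimal, $\gamma$ meets every sufficiently long vertical segment. So for large $k$ the curve $G=f^{-k}(\gamma)$ meets every vertical segment of length $\varepsilon/10$.

Cut $S\smallsetminus G$ along finitely many vertical segments, including the prongs from $Z$ to $G$, into rectangles of diameter less than $\varepsilon/3$. Let $\eta$ be smaller than the width of every rectangle.

The lift of $e$ preserves each lift of $G$ and its two sides. So a point and its image lie in the closure of the same component of the complement of these lifts. That component is a tree of rectangles, glued along vertical segments and stars. Each vertical leaf meets it in a connected set, since a leaf crosses a lift of $G$ at most once. If a whole rectangle separated the point from its image, their projections to $T$ would differ by at least its width. So they lie in the same rectangle, or in rectangles adjoining a common segment or star. Their distance is therefore less than $\varepsilon$.
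\end{proof}

\section{Absorbing errors}\label{s:absorb}

A \emph{disc system} is a finite union of disjoint closed discs in $S^\circ$. The next lemma describes errors that can be absorbed by one commutator.

\begin{lem}\label{l:absorb}
Let $W_\pm$, $L_\pm$, $L$ and $V$ be disc systems, and let $\sigma,\tau$ be homeomorphisms such that
\begin{enumerate}
\item[(a)] $\sigma(W_+)=L_+$, $\sigma(L_-)=W_-$ and $L_+\cap W_-=\varnothing$;
\item[(b)] $\tau(V)=L$;
\item[(c)] the components of the sets $\sigma^k(V)$, $k\geq 0$, are pairwise disjoint, and their diameters tend to zero.
\end{enumerate}
Let $x_\pm$ be supported in $W_\pm$, with $x_+(L_+\cup L_-)\subseteq L$. Then
\[
[\tau,\sigma]\,(x_+x_-)^{-1}=[\tau',\sigma']
\]
for some $\tau',\sigma'$ isotopic to $\tau,\sigma$. If $\sigma$ and $\tau$ are the identity on a set missing all the disc systems, then so are $\sigma'$ and $\tau'$.
\end{lem}
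\begin{proof}
The maps $u_+=\sigma x_+\sigma^{-1}$ and $u_-=\sigma^{-1}x_-\sigma$ are supported in $L_+$ and $L_-$. In particular $u_+$ commutes with $x_-$, so $x_-\sigma x_+=u_+\sigma u_-$. Hence
\[
x_+x_-\sigma=x_+(u_+\sigma u_-)x_+^{-1}=z\cdot w\sigma w^{-1},
\qquad z=x_+u_+u_-x_+^{-1},\quad w=x_+u_-^{-1}.
\]
The map $z$ is supported in $L$, so $z_1=\tau^{-1}z^{-1}\tau$ is supported in $V$. By (c), the infinite product
\[
v=\prod_{k\geq 1}\sigma^kz_1\sigma^{-k}
\]
is a homeomorphism, and $v\sigma v^{-1}=\sigma z_1$. Put $\sigma'=(zw)\sigma(zw)^{-1}$ and $\tau'=\tau v(zw)^{-1}$. Then
\[
[\tau',\sigma']=\tau\sigma z_1\tau^{-1}\cdot zw\sigma^{-1}w^{-1}z^{-1}
=\tau\sigma\tau^{-1}\cdot(z\,w\sigma w^{-1})^{-1}
=[\tau,\sigma](x_+x_-)^{-1}.
\]
The maps $z$, $w$ and $v$ are isotopic to the identity by the Alexander trick, which for $v$ is applied in all the discs at once. The last statement is clear from their supports.
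\end{proof}

We will split errors using the following consequence of the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}.

\begin{lem}\label{l:fragment}
Let $X\subseteq S$ be compact and covered by open sets $U_1,U_2$. A homeomorphism supported in $X$ and sufficiently close to the identity is a product $h_1h_2$, where $h_i$ has compact support in $U_i$. The factors can be made as close to the identity as we wish by taking the homeomorphism close enough.
\end{lem}

\section{The relation away from the marked points}\label{s:relation}

The aim of this section is the following.

\begin{prop}\label{p:relation}
There are a union $D_0$ of disjoint discs about the points of $P$, and representatives $\tilde a,\tilde b,\tilde t_i,\tilde s_i$ of the generators, such that
\begin{itemize}
\item $\tilde a$ and $\tilde b$ are the identity near $P$;
\item the $\tilde t_i$ and $\tilde s_i$ are the identity on $D_0$;
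\item $R=[\tilde a,\tilde b][\tilde t_g,\tilde s_g]\cdots[\tilde t_2,\tilde s_2]$ has compact support in $\mathrm{int}(D_0)\smallsetminus P$.
\end{itemize}
\end{prop}

In \S\ref{ss:fixed} we fix the data that determine how small an error must be. In \S\ref{ss:approx} we construct lifts, depending on a large integer $n$, with an error that small. In \S\ref{ss:remove} we remove the error.

\subsection{Choices independent of $n$}\label{ss:fixed}

\paragraph{General position.}
The complement of a translate of $\Lambda$ consists of finitely many ideal polygons, possibly punctured. So its $r$-neighbourhood has area $O(r\log(1/r))$. It therefore has box dimension $1$, and it meets a transverse arc, or another such lamination transverse to it, in a set of box dimension $0$.

A generic small perturbation moves a set of box dimension $1$ off a set of box dimension $0$. So there is a diffeomorphism $\psi$, equal to the identity near $P$, such that $\psi(\lambda_1\cup\lambda_2)$ misses $Z$ and $\lambda_m\cap(\lambda_0\cup\lambda_3)$. We take $\psi$ so $C^1$-close to the identity that transversality of the $\lambda_i$ is preserved and Lemma \ref{l:close} applies to curves near the perturbed laminations. From now on $\lambda_1$ and $\lambda_2$ denote their images under $\psi$.

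Let $D$ be a union of small closed discs about the points of $Z$, on which $F$ is a similarity and which miss $\lambda_0,\lambda_1,\lambda_2,\lambda_m$. Let $D^P$ be the union of those centred at points of $P$. We take these small enough to miss all simple closed geodesics and all the $\lambda_i$. Put $D_0=F(D^P)\subset\mathrm{int}(D^P)$.

Each piece of $(\lambda_1,\lambda_2)$ is a disc containing at most one component of $D_0$. Where it contains one, join that component to the boundary of the piece by an arc. Let $Z_+$ be the union of $\lambda_1$, $\lambda_2$, $D_0$ and these arcs. Define $Z_-$ in the same way from $(\lambda_0,\lambda_3)$. The components of $S\smallsetminus Z_\pm$ are open discs. We choose the arcs in general position, missing $D\smallsetminus D^P$, and disjoint from one another inside $D^P$. Then
\[
Z_+\cap Z_-=D_0\sqcup K,
\]
where $K$ is a compact set of box dimension $0$ that misses $\lambda_m\cup D$.

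\paragraph{Moving $K$ off itself.}
Both $\lambda_m$ and $\lambda_0=a\lambda_m$ are $\cV$-transverse. Hence $f$ determines a bijection from the vertical segments and stars that make up $S\smallsetminus\lambda_m$ to those that make up $S\smallsetminus\lambda_0$. Increasing maps between intervals form a convex set. So there is a homeomorphism
\[
\varphi\colon S\smallsetminus\lambda_m\longrightarrow S\smallsetminus\lambda_0,
\]
smooth away from $Z$, that induces this bijection and equals $F$ on $D$.

Compose $\varphi$ with a short flow along vertical leaves, supported near $\varphi(K)$ and without fixed points on it. Such a flow exists because $\varphi(K)$ is totally disconnected. Since $K\times K$ has box dimension $0$, for almost every time we obtain $\varphi(K)\cap K=\varnothing$. Also $\varphi(K)$ misses $D_0=\varphi(D^P)$.

Choose an open set $O_K\supset K$ whose closure misses $\lambda_m\cup D$, such that $\varphi(\overline{O}_K)$ misses $K\cup D_0$. Put $O=O_K\cup\mathrm{int}(D^P)$. Choose an open neighbourhood $O'$ of $K\cup D_0$ whose closure lies in $O$ and misses $\varphi(\overline{O}_K)$.

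\paragraph{Disc systems.}
The compact set $S\smallsetminus O'$ misses $Z_+\cap Z_-$. It is therefore covered by the interiors of disc systems $W_\pm\subset S\smallsetminus Z_\pm$, with at most one disc in each piece.

The class $s$ takes $(\lambda_1,\lambda_2)$ to $(\lambda_0,\lambda_3)$, up to the perturbation $\psi$, and so matches their pieces. For each disc of $W_+$, choose a disc in the matching piece of $(\lambda_0,\lambda_3)$ that misses $W_-$; these form $L_+$. For each disc of $W_-$, choose a disc in the matching piece of $(\lambda_1,\lambda_2)$ that misses $W_+$; these form $L_-$. We take all these discs to be disjoint from each other, from $D_0$ and from every $\lambda_i$. Let $L$ be a slightly larger disc system, still missing $D_0$ and the $\lambda_i$, that contains $L_+\cup L_-$ in its interior.

\paragraph{The tolerance.}
Two applications of Lemma \ref{l:fragment} give $\varepsilon>0$ with the following property. Let $e$ be $\varepsilon$-close to the identity and equal to it near $P$. Then $e=yx'$, where $y$ has compact support in $O$ and is isotopic to the identity, and $x'$ is the identity on $O'$. Write $y=y_Ky_P$ according to the two parts of $O$. The map $x'\cdot\varphi y_K\varphi^{-1}$ is supported in $S\smallsetminus O'$, and we have
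\begin{equation}\label{eq:split}
x'\cdot\varphi y_K\varphi^{-1}=x_+x_-,\qquad
\mathrm{supp}(x_\pm)\subseteq W_\pm,\qquad x_+(L_+\cup L_-)\subseteq L.
\end{equation}
Let $G$ and $\eta$ be given by Lemma \ref{l:small} for this $\varepsilon$. Let $D'\subset D$ be a union of smaller concentric discs that misses $G$, with $F(D')\subset D'$.

\subsection{An approximate solution}\label{ss:approx}

Let $n$ be large. Let $A$ be the geodesic in the class $ba^{-n-1}[G]$. For $0\leq i<m$, let $A_i$ be the geodesic in the class $y_i\cdots y_1a[A]$, moved by $\psi$ if $i=1,2$. By Lemma \ref{l:converge}, $A$ converges to $\lambda_m$ and $A_i$ converges to $\lambda_i$. These curves are tame, and by Lemma \ref{l:close} they are pairwise in minimal position.

\paragraph{A lift of $a$.}
The curves $A$ and $A_0$ are $\cV$-transverse. So $F(A)$ and $A_0$ are isotopic $\cV$-transverse curves. Corresponding lifts of them project to the same axis in $T$, and bound a strip free of singular points. Thus there is a map $\Phi$, the composite of $F$ and a leafwise map, with
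\[
\Phi(A)=A_0.
\]
By convexity again, for large $n$ we can arrange that $\Phi=\varphi$ on $\overline O\cup D$.

The sequence $\Phi$ is bounded. Indeed, the strips just mentioned have bounded height, since their sides have bounded slope and they contain no singular point. Moreover $A$ and $A_0$ cut the vertical leaves into segments of bounded length.

\paragraph{The last curve.}
Let $E$ be the geodesic in the class $b^{-1}[A_{m-3}]$. Its limit is not $\Lambda$, because $\lambda_{m-3}\neq\lambda_m$. The curves $G$ and $\Phi^{-1}(G)$ are $\cV$-transverse and miss $D'$. By Lemmas \ref{l:squeeze} and \ref{l:close}, there is a leafwise $\omega$ such that
\[
G_1=\omega F^{-n}(G)\qquad\text{and}\qquad G_2=\omega F^{-n}\Phi^{-1}(G)
\]
are tame with limit $\Lambda$, miss $D_0$, and are each in minimal position with $E$. We need no control over their position relative to each other.

Lemma \ref{l:match} gives a bounded representative $B_0$ of $b$, equal to the identity on $D_0$, that carries $(G_2,E)$ to $(A,A_{m-3})$. Define
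\[
A_m=B_0(G_1).
\]
Its class is $ba^{-n}[G]=ca[A]$, and it is in minimal position with $A_{m-3}$. Altering $B_0$ inside pieces, so that it takes small discs missing $G_1$ onto the discs of $L$, we arrange that $A_m$ misses $L$.

\paragraph{Lifts of the letters of $c$.}
We want lifts for which the $i$-th letter takes $A_{i-1}$ to $A_i$. Each generator in $c$ occurs once as some $y_i$ and once as some $y_j^{-1}$. Its lift must therefore carry
\[
(A_{i-1},A_j)\quad\text{to}\quad(A_i,A_{j-1}),
\]
and there is no other condition. By Lemmas \ref{l:generators} and \ref{l:match}, there are bounded lifts with this property that are the identity on $D_0$. The curve $A_m$ occurs only for the generator $y_m$, in the target pair $(A_m,A_{m-3})$. For that generator we apply Lemma \ref{l:match} with target $(G_1,E)$ and compose with $B_0$.

We choose the lifts $\sigma$ of $s$ and $\tau$ of $t$ with more care. They carry
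\[
\sigma\colon(A_1,A_2)\longmapsto(A_0,A_3),\qquad
\tau\colon(A_2,A_3)\longmapsto(A_1,A_4).
\]
For large $n$, the discs of $W_+\cup L_-$ lie in pieces of $(A_1,A_2)$, and the discs of $L_+\cup W_-$ lie in the matching pieces of $(A_0,A_3)$. So we can alter $\sigma$ inside pieces, away from $D_0$, to satisfy condition (a) of Lemma \ref{l:absorb}.

Next cut $S\smallsetminus D_0$ along $A_1\cup A_2\cup\partial W_+\cup\partial L_-$ into finitely many connected open \emph{cells}. We are still free to alter $\sigma$ inside the cells. Choose the following small discs, pairwise disjoint and each lying in a cell.
\begin{itemize}
\item For each disc of $L$, choose a disc in the piece of $(A_2,A_3)$ that $t$ matches with the piece containing that disc. These form $V$.
\item For each cell $\Pi$, choose a disc $V_\Pi\subset\sigma(\Pi)$.
\end{itemize}
Identify each chosen disc with the unit disc. Alter $\sigma$ so that it maps every chosen disc lying in a cell $\Pi$ into $V_\Pi$ by a similarity of ratio less than $1/2$. All forward images of $V$ then lie in the discs $V_\Pi$, which miss $V$, and they shrink geometrically. This gives condition (c). Finally, alter $\tau$ inside pieces, away from $D_0$, to obtain (b).

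Let $C$ be the value of the word $c$ on these lifts. It is bounded, it is the identity on $D_0$, and $C(A_0)=A_m$. We write $C=C_0[\tau,\sigma]$, where $C_0$ is the product of the other commutators.

\paragraph{The error.}
Put $B=B_0\omega F^{-n}$, which represents $ba^{-n}$, and define $e$ by
\begin{equation}\label{eq:error}
C\Phi=B\,(e\Phi)\,B^{-1}.
\end{equation}

\begin{lem}\label{l:error}
For large $n$, the map $e$ is $\varepsilon$-close to the identity. It equals the identity near $P$.
\end{lem}
\begin{proof}
By \eqref{eq:relation}, $e=B^{-1}C\Phi B\Phi^{-1}$ is isotopic to the identity. It is the identity near $P$, where $C=\mathrm{id}$, $\Phi=F$ and $B=F^{-n}$. It preserves $G$, since
\[
G\xmapsto{\ B\Phi^{-1}\ }A\xmapsto{\ \Phi\ }A_0\xmapsto{\ C\ }A_m\xmapsto{\ B^{-1}\ }G.
\]
Now write
\[
e=F^n\omega^{-1}\,\Psi\,\omega F^{-n}\Phi^{-1},\qquad \Psi=B_0^{-1}C\Phi B_0.
\]
The sequence $\Psi$ is bounded and represents $a$. Lift $F$, $\Phi$ and $\Psi$ compatibly with one lift of $f$, and lift $\omega$ along its isotopy. On projections to $T$, the map $\omega$ has no effect and the maps $F$ and $\Phi$ act exactly as $f$. The map $\Psi$ acts as $f$ up to an error of at most some constant $M$, independent of $n$. So $e$ changes projections to $T$ by at most $M\kappa^{-n}$. This is less than $\eta$ for large $n$, and Lemma \ref{l:small} applies.
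\end{proof}

\subsection{Removing the error}\label{ss:remove}

\begin{proof}[Proof of Proposition \ref{p:relation}]
Fix $n$ as in Lemma \ref{l:error}, and write $e=yx'$ as in \S\ref{ss:fixed}. Set
\[
\tilde a=y^{-1}(e\Phi)y=x'\Phi y=x'\cdot(\Phi y\Phi^{-1})\cdot\Phi .
\]
Since $\Phi=\varphi$ on $O$, equation \eqref{eq:split} gives
\[
\tilde a=x_+x_-\,R\,\Phi,\qquad R=Fy_PF^{-1}.
\]
The map $R$ has compact support in $\mathrm{int}(D_0)\smallsetminus P$, and so commutes with $x_\pm$.

Put $\tilde b=By\,\tilde a^{\,n}$. This represents $b$, and it is the identity near $P$. By \eqref{eq:error},
\[
\tilde b\,\tilde a\,\tilde b^{-1}=C\Phi=C_0\,[\tau,\sigma]\,(x_+x_-)^{-1}R^{-1}\,\tilde a .
\]
By Lemma \ref{l:absorb}, $[\tau,\sigma](x_+x_-)^{-1}=[\tilde t,\tilde s]$ for representatives $\tilde t,\tilde s$ of $t,s$ that are the identity on $D_0$. Therefore
\[
[\tilde a,\tilde b]\,C_0\,[\tilde t,\tilde s]=R.
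\]

Finally, $\tilde a$ is a similarity near $P$. Compose it on the right with a homeomorphism supported in discs about $P$ on which $\tilde b$ is the identity, so as to make it the identity near $P$. This changes neither its mapping class nor $[\tilde a,\tilde b]$.
\end{proof}

\section{The action near the marked points}\label{s:punctures}

\begin{thm}\label{t:orbit}
The orbit-pushing homomorphism $\rho$ lifts to an action of $\pi$ by homeomorphisms on the blow-up of $S$ at $P$. The action on each boundary circle can be taken to be conjugate to any given action $\theta\colon\pi\to\Homeo^+(S^1)$ with Euler number $\pm(2g-2)$.
\end{thm}
\begin{proof}
Start with the lifts of Proposition \ref{p:relation}. We alter them inside $\mathrm{int}(D_0)\smallsetminus P$, which does not affect their classes in $\Mod$, and we treat each component separately. Identify the component with $S^1\times\bR$, the coordinate $r\in\bR$ tending to $+\infty$ at the marked point. We may assume that $\tilde a$, $\tilde b$ and $R$ are the identity for $r\geq 0$. By the \emph{relator} we mean the product of commutators in Proposition \ref{p:relation}, evaluated on the current lifts.

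On this cylinder $R$ is isotopic to the $\pm(2g-2)$-th power of the Dehn twist. To see this, forget the other marked points; it is then the relation in the disc-pushing subgroup \cite[\S 4.2]{FM}.

Call a homeomorphism of the cylinder \emph{radial} if it has the form $\mathrm{id}\times k$. For each generator $\gamma$, choose an isotopy from the identity to $\theta(\gamma)$. The \emph{fading} of $\gamma$ over an interval is the level-preserving homeomorphism that is the identity before the interval, performs the isotopy across it, and is $\theta(\gamma)\times\mathrm{id}$ after it.

Let $V_i=S^1\times(i+2,i+3)$ for $0\leq i\leq N+1$, with $N$ to be specified. We identify these annuli with each other by translation.

\emph{Step 1.} Choose a radial $k$ with compact support in $r<3$ that moves the support of $R$ into $V_0$. Multiply $\tilde t$ and $\tilde s$ by $R^{-1}$ and $k$ respectively. The relator becomes $R[R^{-1},k]=kRk^{-1}$. Call this $R'$.

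\emph{Step 2.} Multiply $\tilde b$ by the fading of $b$ over $[0,1]$. Multiply $\tilde a$ by a radial map with compact support in $r>1$ that translates $V_i$ to $V_{i-1}$ for $1\leq i\leq N+1$. These two factors commute, so the relator is unchanged.

\emph{Step 3.} Multiply every generator other than $\tilde b$ on the left by its fading over one closed interval inside $(N+3,N+4)$. Every generator $\gamma$ now equals $\theta(\gamma)\times\mathrm{id}$ for large $r$. Because $\theta$ is a homomorphism, the relator becomes $R'R''$, where $R''$ is level-preserving with compact support in $V_{N+1}$.

The twisting number of $R''$ is the Euler number of $\theta$, up to a fixed sign. After conjugating $\theta$ by a reflection if necessary, it is opposite to that of $R'$. Translated into one annulus, $R'R''$ then lies in the identity component of the group of compactly supported homeomorphisms. That group is perfect \cite{And,EK,Mat}, so
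\[
R'R''=u_1\cdots u_N
\]
with each $u_i$ a commutator. The translated maps do not depend on $N$, so we may use this equation to specify $N$.

\emph{Step 4.} The map $\tilde a$ still translates $V_i$ to $V_{i-1}$ for $1\leq i\leq N+1$. Let $v$ have components $v_i$ compactly supported in $V_i$, with $v_0=1$. Then $[v,\tilde a]$ has components $v_iv_{i+1}^{-1}$, where $v_{N+2}=1$. Every sequence whose ordered product is trivial arises in this way. So we can choose $v$ such that these components are
\[
(R')^{-1},\ u_1,\ \dots,\ u_N,\ (R'')^{-1}.
\]
Replace $\tilde a$ by $v\tilde av^{-1}$ and $\tilde b$ by $\tilde bv^{-1}$. This multiplies the relator on the left by $[v,\tilde a]$. The new relator is $u_i$ on $V_i$ for $1\leq i\leq N$, and the identity elsewhere on the cylinder. It is thus a single commutator of maps supported in $V_1\cup\dots\cup V_N$, where $\tilde t$ and $\tilde s$ are the identity. Multiply $\tilde t$ and $\tilde s$ by two such maps whose commutator is its inverse.

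After this has been done at every point of $P$, the relator is the identity and we have an action of $\pi$ on $S^\circ$ lifting $\rho$. It equals $\theta\times\mathrm{id}$ for large $r$, and so extends over the circles $r=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:point}]
Apply Theorem \ref{t:orbit} with $\Delta$ generated by a free involution and with $\theta$ Fuchsian. Collapse the second boundary circle to a point and forget that it is marked. This gives the action on $\hat S$. Collapsing the remaining circle gives the action on $(S,p)$.
\end{proof}

\section{Disc-pushing and applications}\label{s:disc}

To prove Theorem \ref{t:disc} we attach an annulus that joins the Fuchsian action to the trivial one. This is possible once $\pi$ is replaced by its central extension.

\begin{proof}[Proof of Theorem \ref{t:disc}]
Take the action of $\pi$ on $\hat S$ from Theorem \ref{t:point}, and identify $\partial\hat S$ with $\bR/\mathbb Z$. Let $\tilde\pi$ be the group of all lifts to $\bR$ of the boundary homeomorphisms. It is a central extension of $\pi$ by the group generated by $z(x)=x+1$. Let it act on $\hat S$ through $\pi$, and on the open annulus
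\[
Y=\bR^2/\big((x,y)\sim(x+1,y+1)\big)
\]
by $\gamma(x,y)=(\gamma x,y)$.

Compactify the end $x-y\to+\infty$ by a circle with coordinate $x$ mod $1$, and the end $x-y\to-\infty$ by a circle with coordinate $y$ mod $1$. Each $\gamma$ changes $x-y$ by a bounded amount, so the action extends continuously. On the first circle it agrees with the action on $\partial\hat S$. On the second it is trivial.

Glue the first circle to $\partial\hat S$. We obtain an action of $\tilde\pi$ on a surface homeomorphic to $\hat S$, fixing the boundary pointwise. The element $z$ is the identity outside $Y$ and a single Dehn twist on $Y$. Modulo this twist, the mapping class of any element is the point-pushing class of its image in $\pi$. So the map from $\tilde\pi$ to the mapping class group relative to the boundary is an isomorphism onto the disc-pushing subgroup. Its inverse, followed by the action, is the required lift. For handle-pushing, extend by the identity over the attached torus.
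\end{proof}

The Atiyah--Kodaira bundles are fibrewise cyclic branched covers of a product, branched along the graphs of a free action. Bestvina, Church and Souto \cite{BCS} show that, when the order of the cover is at least $3$, they have no smooth flat connection invariant under the deck group. The topological statement is the opposite.

\begin{coro}
Let $\Delta$ act freely on $S$ and let $u\colon\Sigma\to S$ be a finite cover. Let $X\to\Sigma$ be a fibrewise regular branched cover of $\Sigma\times S$, branched along the graphs of the maps $\delta u$, $\delta\in\Delta$. Then $X$ has a topological flat structure that is invariant under the deck group.
\end{coro}
\begin{proof}
A bundle with fibre $(S,P)$ is determined by its monodromy. So Theorem \ref{t:orbit}, with the boundary circles collapsed, gives a topological flat structure on $\Sigma\times S$ in which these graphs are leaves. If $\Delta$ is trivial, use Theorem \ref{t:point} instead. Over a small disc in $\Sigma$ the structure is a product, and so is the branch locus. Its pull-back to $X$ is therefore a flat structure, and it is invariant by construction.
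\end{proof}

Finally, point-pushing on a product is the product of the point-pushing maps of the factors. Theorem \ref{t:point} therefore has the following consequence in higher dimensions. It contrasts with Tshishiku's theorem \cite{Tsh} that point-pushing on a product of surfaces of genus at least $2$ is not realised by diffeomorphisms.

\begin{coro}
Let $M$ be a product of closed oriented surfaces of genus at least $2$ and a closed simply-connected manifold. Then the point-pushing homomorphism of $M$ lifts to $\Homeo(M,p)$. \qed
\end{coro}

\end{document}
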